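\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\e}{\varepsilon}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}

\begin{document}

\title{Square root cancellation for high moments of smooth Weyl sums}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The discrete restriction conjecture for the curve $(n,n^d)$ predicts square root cancellation in $L^p$ for $p\le 2d+2$. For large $d$ and bounded coefficients supported on smooth numbers, we prove it for $p\le d^{1-\delta}$. For $p$ up to nearly $d/2$ we prove it with a loss $N^{O(1/\sqrt d)}$. In particular, if $s\le d^{1-\delta}$, then $X^{s/d-o(1)}$ integers up to $X$ are sums of $s$ positive $d$-th powers.
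\end{abstract}
\maketitle

\section{Introduction}

Throughout the paper $d\ge3$ is an integer, $\T=\mathbb R/\Z$ and $e(x)=e^{2\pi ix}$. We write $\cA(N,R)$ for the set of positive integers up to $N$ with no prime factor larger than $R$. For fixed $\eta>0$, the set $\cA(N,N^\eta)$ contains a positive proportion of the integers up to $N$. Moments of Weyl sums over these sets are the basic input in the modern theory of Waring's problem. Our main result determines them in a range of length $d^{1-\delta}$.

\begin{theorem}\label{thm1}
Let $\delta>0$, let $d$ be sufficiently large in terms of $\delta$, and let $2\le p\le d^{1-\delta}$. For every $\e>0$ there is an $\eta>0$ such that
\begin{equation}\label{eq1}
\Big\|\sum_{n\in\cA(N,N^\eta)}a_ne(n^dx)\Big\|_{L^p(\T)}\le C_{d,\e}\,N^{\frac12+\e}\max_n|a_n|
\end{equation}
for all $N$ and all complex $a_n$.
\end{theorem}

The exponent $\frac12$ is optimal by Parseval's identity. For $a_n=1$, the peak at $x=0$ shows that (\ref{eq1}) cannot hold for all $\e$ once $p>2d$.

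Our starting point is the following problem, which motivates the Stein--Tomas type and decoupling estimates of Li \cite{Li}. The essential case is the endpoint $p=2d+2$.

\begin{conjecture}\label{conj}
For $2\le p\le 2d+2$ and $\e>0$,
$$
\Big\|\sum_{n\le N}a_ne(nx_1+n^dx_2)\Big\|_{L^p(\T^2)}\lesssim N^\e\Big(\sum_{n\le N}|a_n|^2\Big)^{\frac12}.
$$
\end{conjecture}

The factor $e(nx_1)$ can be absorbed into $a_n$. Thus Theorem \ref{thm1} gives the conjectured inequality for $p\le d^{1-\delta}$ and coefficients of constant modulus on $\cA(N,N^\eta)$, with arbitrary phases. We can also reach a fixed proportion of the conjectured range, at the price of an exponent which tends to zero with $1/d$.

\begin{theorem}\label{thm2}
Let $0<\theta<\frac12$. There is a constant $C_\theta$ such that, for every $d$ and $2\le p\le\theta d$, the estimate \eqref{eq1} holds with $\e=C_\theta d^{-1/2}$ and some $\eta>0$.
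\end{theorem}

Let us compare these results with earlier work. Square root cancellation in $L^{2s}$ follows from the theorem of Salberger and Wooley \cite{SW} when $d$ exceeds roughly $(2s)^{4s}$. That theorem needs no smoothness, but it covers only $p\lesssim\log d/\log\log d$. For smooth numbers, Wooley \cite{W94} showed that the loss is very small, though positive, when $p=o(\sqrt d)$. For $p=\theta d$, the iterative method of Vaughan \cite{V} and Wooley \cite{W92,W95} gives (\ref{eq1}) with an $\e=\e(\theta)$ which does not decay as $d$ grows. We are not aware of an earlier proof of the sharp exponent for $p$ as large as any fixed power of $d$.

More is known for large $p$, where the peaks dominate. The sharp supercritical form of Conjecture \ref{conj} holds for $p\ge d(d+1)$ by Lai and Ding \cite{LD}, who used \cite{BDG}; see \cite{B,HW} for the cubic case. Recently Chow and Dietmann \cite{CD} obtained nearly sharp moments of order $Cd$ for a special set of smooth numbers, and with them a linear bound in Waring's problem. Davidson \cite{Da} sharpened their estimates. These results do not concern $p\le 2d$.

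Let $\mathcal N_{s,d}(X)$ be the number of integers up to $X$ which are sums of $s$ positive $d$-th powers. Trivially $\mathcal N_{s,d}(X)\le X^{s/d}$, and it is an old question whether this is the true order for $s<d$ (see \cite{EG}).

\begin{corollary}\label{cor}
If $d$ is large in terms of $\delta$ and $s\le d^{1-\delta}$, then $\mathcal N_{s,d}(X)=X^{s/d-o(1)}$. If $2s\le\theta d$ with $\theta<\frac12$, then $\mathcal N_{s,d}(X)\gtrsim X^{\frac sd(1-2C_\theta d^{-1/2})}$.
\end{corollary}

Indeed, let $f$ be the sum in (\ref{eq1}) with $a_n=1$ and $N=(X/s)^{1/d}$. The Cauchy--Schwarz inequality gives $\mathcal N_{s,d}(X)\ge f(0)^{2s}/\|f\|_{2s}^{2s}$. Now apply Theorem \ref{thm1} with $\delta/2$, or Theorem \ref{thm2}.

We do not prove Conjecture \ref{conj} itself. Both the smoothness of the frequencies and the boundedness of the coefficients are used in an essential way.

Here is an outline of the proof of Theorem \ref{thm1}. If it fails, we take an extremal sum $f$ and an extremal level set $E$. The part of $f$ over multiples of $q$ is constant on cosets of a group of order $q^d$. Extremality then forces $E$ to have density at least $q^{-p}$ in such cosets. This use of factors and cosets goes back to \cite{V}, and its formulation through level sets is close to \cite{CD}.

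Next we average $|f|^2$ over the cosets and remove the diagonal. The new polynomial has much smaller coefficient norm, but it is still large on a part of $E$. We repeat this step, which is a relative of Wooley's repeated differencing \cite{W92}. On a logarithmic scale, each repetition can multiply the gain by about $d/p$. After $O(1/\delta)$ steps we obtain a congruence with almost as many non-diagonal solutions as diagonal ones. The point is that the number of its variables depends on $\delta$ only, and not on $p$.

To rule out such a congruence we use the determinant method of Bombieri and Pila \cite{BP} and Heath-Brown \cite{HB}. We need a version for approximate solutions, similar in spirit to the real result of Habegger \cite{Ha}; it is proved in Section \ref{alg-sec}. For Theorem \ref{thm2}, the repeated squaring is replaced by a density increment argument.

We write $\ell$ for a prime, $v_\ell$ for the $\ell$-adic valuation, and $\omega(q)$ for the number of primes dividing $q$. We often use the bound $C^{\omega(q)}\lesssim_{C,\e}q^\e$. Implicit constants may depend on $d$.

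\section{Proof of Theorem \ref{thm1}}

\subsection{An extremal level set}\label{extremal}
Fix $d$ and $p\ge2$. Let $S(M,R)$ be the supremum of $\int_\T|\sum a_ne(n^dx)|^p$ over all coefficients with $|a_n|\le1$ supported on the squarefree elements of $\cA(M,R)$. Let $\Delta\ge0$ be the least number such that for every $\e>0$ there is an $\eta>0$ with $S(N,N^\eta)\lesssim_\e N^{p/2+\Delta+\e}$. Using the trivial bound when $M\le N^{\e/p}$, and decreasing $\eta$, we get
\begin{equation}\label{unif}
S(M,N^\eta)\lesssim_\e N^\e M^{p/2+\Delta}\qquad(1\le M\le N).
\end{equation}
Every integer is uniquely a square $m^2$ times a squarefree number. By Minkowski's inequality, the left side of (\ref{eq1}) with $|a_n|\le1$ is
$$
\lesssim N^\e\sum_{m\le\sqrt N}(N/m^2)^{\frac12+\frac\Delta p}\lesssim N^{\frac12+\frac\Delta p+2\e}.
$$
So it suffices to prove that $\Delta=0$ for $p=d^{1-\delta}$, and that $\Delta/p=O_\theta(d^{-1/2})$ for $p=\theta d$.

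Suppose that $\Delta>0$. Along a sequence $N\to\infty$ there are $2\le R=N^{o(1)}$ and sums $f$, admissible for $S(N,R)$, with $\int|f|^p=N^{p/2+\Delta+o(1)}$. We work with large $N$ in this sequence, and write $A\lessapprox B$ for $A\le N^{o(1)}B$. Dyadic pigeonholing gives a $Z\ge1$ such that
\begin{equation}\label{E}
E:=\{x:|f(x)|\ge2Z\sqrt N\}\quad\text{satisfies}\quad|E|Z^p=N^{\Delta+o(1)}.
\end{equation}
In particular $Z\ge N^{\Delta/(2p)}$ and $|E|\ge Z^{-p}$.

A {\it $u$-piece} is a subsum of $f$ in which every $n$ is divisible by $u$. It is a function of $u^dx$, and so it is invariant under the subgroup
$$
\Gamma_u:=u^{-d}\Z/\Z\subset\T .
$$
By (\ref{unif}) and Chebyshev's inequality, every $u$-piece $g$ obeys
\begin{equation}\label{cheb}
\big|\{|g|\ge Y\sqrt{N/u}\,\}\big|\lessapprox N^\Delta Y^{-p}\lessapprox(Z/Y)^p|E|\qquad(Y>0).
\end{equation}

\subsection{Dense cosets}\label{cosets}

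\begin{lemma}\label{split}
Let $g$ be a $u$-piece with $|g|\ge V$ on a set $F$ of positive measure, and let $R\le U\le V/2$. Then there are a squarefree $q\in(U/R,U]$, a subsum $g'$ of $g$ which is a $uq$-piece, and a set $F'\subset F$ such that $|F'|\ge|F|/U$ and $|g'|\ge V/(2U)$ on $F'+\Gamma_q$.

If $g=f$, $u=1$ and $V=2Z\sqrt N$, then moreover
\begin{equation}\label{sat}
|F'+\Gamma_q|\lessapprox U^{p/2}|E|.
\end{equation}
\end{lemma}

\begin{proof}
The terms with $n/u\le U$ contribute at most $V/2$. For every other term, $n/u$ has a divisor in $(U/R,U]$, and we choose one. This splits the rest of $g$ into at most $U$ subsums, and the first claim follows by pigeonholing. For the second, use (\ref{cheb}) with $Y=Z\sqrt q/U$.
\end{proof}

We combine this lemma with a simple observation. Let $\Gamma\subset\T$ be a finite subgroup. Then at least half of $F'$, in measure, lies in cosets of $\Gamma$ in which
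\begin{equation}\label{pop}
\text{the density of $F'$ is at least }\ \frac{|F'|}{2|F'+\Gamma|}.
\end{equation}

The next lemma lets us discard frequencies which interact badly with the moduli, before the moduli are chosen.

\begin{lemma}\label{clean}
Fix $r\in\mathbb N$ and $c,\kappa>0$ with $\kappa p>2r$, and let $N^c\le U_1\le\dots\le U_r$. For each $i$ and $q\le U_i$, let $\cD_i(q)$ be a set of $\lessapprox1$ integers, all at least $U_i^\kappa$. For $\mathbf q=(q_1,\dots,q_r)$ with $q_i\le U_i$, let $f_{\mathbf q}$ be the subsum of $f$ over those $n$ having no divisor in $\bigcup_i\cD_i(q_i)$. Then there is a set $F_0\subset E$ with $|F_0|\ge|E|/2$ on which $|f_{\mathbf q}|\ge Z\sqrt N$ for every $\mathbf q$.
\end{lemma}

\begin{proof}
Sort each discarded $n$ by the least $i$, and then the least $u\in\cD_i(q_i)$, with $u\mid n$. This writes $f-f_{\mathbf q}$ as a sum of at most $K\lessapprox1$ terms. The term indexed by $(i,u)$ is a $u$-piece depending only on $q_1,\dots,q_i$ and $u$. By (\ref{cheb}), its modulus exceeds $Z\sqrt N/K$ on a set of measure $\lessapprox U_i^{-\kappa p/2}|E|$. For each $i$ there are $\lessapprox U_i^r$ such sets. Their union has measure $o(|E|)$, and we remove it from $E$.
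\end{proof}

\subsection{Choice of the moduli}
The arithmetic input for Theorem \ref{thm1} is the following estimate, proved in Section \ref{alg-sec}.

\begin{proposition}\label{prop-cong}
Let $t\ge1$, let $J$ be sufficiently large in terms of $t$ alone, and let $\sigma_1,\dots,\sigma_t\in\{\pm1\}$. Let $q$ be squarefree, with $q\le N^{1/J}$ and $q^d\ge N^J$. Then there are $O(N^{\frac t3+\frac1{10}})$ tuples of integers $1\le n_1,\dots,n_t\le N$, coprime to $q$, such that
\begin{equation}\label{cong}
\sum_{i=1}^t\sigma_in_i^d\equiv0\pmod{q^d},\qquad\gcd(\sigma_in_i^d+\sigma_jn_j^d,\,q^d)\le N^3\quad(i<j).
\end{equation}
\end{proposition}

Let $0<\delta<\frac12$, and set
$$
p=d^{1-\delta},\qquad\rho=d^{\delta/2},\qquad m=\lceil4/\delta\rceil+1,\qquad T=2^{m+1}.
$$
Choose $J\ge T$ admissible in Proposition \ref{prop-cong} for all $t\le T$. The numbers $m,T,J$ depend only on $\delta$, and $d$ is large in terms of them. Define
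$$
U_{m+1}=N^{4J/d},\qquad W_1=\min\big(Z^{1/p},\,U_{m+1}^{\rho^{-m}}\big),\qquad W_{i+1}=W_i^\rho\quad(1\le i\le m),
$$
and put $U_i=W_i$ for $i\le m$. All of these exceed a fixed positive power of $N$. We have $W_{m+1}\le U_{m+1}$ and $U_m^d\le N$. Since $\rho^{m-1}\ge p^2$,
\begin{equation}\label{dich}
\text{either}\quad W_{m+1}=U_{m+1}\quad\text{or}\quad U_m\ge Z^p.
\end{equation}

Let $\cD_i(q)$ consist of the divisors of $q$ larger than $U_i^{1/(2T)}$. When $i=m+1$, we also include every $a\le N$ for which there is $1\le b<a$ with
\begin{equation}\label{bad}
\gcd(a,b)=1,\qquad\gcd(a^d\pm b^d,q^d)>N^3
\end{equation}
for some choice of sign. There are $\lessapprox1$ such $a$. Indeed, there are $\lessapprox1$ choices for the second gcd $Q$, and $\lessapprox1$ choices for $a/b$ modulo $Q$, which is a $2d$-th root of unity. As $Q>N^2$, this residue determines $(a,b)$. Also $2a^d>N^3$, so that $a\ge U_{m+1}^{1/(2J)}$. Hence Lemma \ref{clean} applies with $r=m+1$ and $\kappa=1/(2J)$, and gives a set $F_0$.

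\begin{lemma}\label{nest}
There are squarefree $q_i\in(U_i/R,U_i]$ and sets $F_0\supset F_1\supset\dots\supset F_{m+1}$ with the following properties for $1\le i\le m+1$. We have $|F_i|\ge U_i^{-2}|E|$, and for every $x\in F_i$ the density of $F_{i-1}$ in $x+\Gamma_{q_i}$ is at least $W_i^{-p}$.
\end{lemma}

\begin{proof}
Suppose that $F_{i-1}$ has been constructed. Then $|F_{i-1}|\ge U_i^{-1/2}|E|$.

If $U_i=W_i$, apply Lemma \ref{split} to $f$, $F_{i-1}$ and $U_i$. We get $q_i$ and $F'$ with $|F'|\ge U_i^{-3/2}|E|$. By (\ref{sat}) and (\ref{pop}), half of $F'$ lies in cosets where $F'$ has density $\gtrapprox U_i^{-(p+3)/2}$. We take this part as $F_i$.

Otherwise $i=m+1$, and (\ref{dich}) gives $|F_m|\ge U_m^{-2}Z^{-p}\ge U_m^{-3}$. Let $q_i$ be any prime in $(U_i/2,U_i]$, and use (\ref{pop}) with $F'=F_m$. The resulting density is at least $\frac12U_m^{-3}\ge W_{m+1}^{-p}$.
\end{proof}

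\subsection{Repeated squaring}
Let $\mathcal B$ be the set of $n\le N$ with no divisor in $\bigcup_i\cD_i(q_i)$. For $w\in\Z^{\mathcal B}$, put $|w|=\sum|w_n|$ and $\phi(w)=\sum w_nn^d$. A {\it polynomial of order $t$} is an expression
$$
P(x)=\sum_{0<|w|\le t}c_wN^{-|w|/2}e(\phi(w)x),\qquad c_w=O(1).
$$
Terms with equal frequencies are not combined. We set $\cE(P)=\sum_w|c_w|^2N^{-|w|}$.

If $P$ has order $t$, then $|P|^2-\cE(P)$ has order $2t$. Its coefficient at $v\ne0$ is
$$
\sum_{w-w'=v}c_w\overline{c_{w'}}\,N^{-(|w|+|w'|-|v|)/2}.
$$
To see that this is $O(1)$, let $s$ be the sum of $|w_n|$ over $n$ outside the support of $v$. For given $s$ there are $O(N^s)$ choices of $w$, and each has $|w|+|w'|\ge|v|+2s$.

Now let $P_0=f_{\mathbf q}/\sqrt N$, and for $1\le i\le m+1$ define
$$
P_i(x)=q_i^{-d}\sum_{a\in\Gamma_{q_i}}|P_{i-1}(x+a)|^2-\cE(P_{i-1}).
$$
Then $P_i$ has order $2^i$ and involves only those $w$ with $q_i^d\mid\phi(w)$. We have $\cE(P_0)\le1$, and we claim that
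\begin{equation}\label{energy}
\cE(P_i)\le W_i^{-d/2}\qquad(1\le i\le m).
\end{equation}
Let us count the relevant $w$ with $|w|=t$. Pick $n$ with $w_n\ne0$, and let $q'$ be the largest divisor of $q_i$ coprime to $nw_n$. Since $n\in\mathcal B$, we have $q'\ge W_i^{2/3}$. There are $\lessapprox N^{t-1}$ choices for $q'$, the value $w_n$ and the rest of $w$. Given these, $n$ lies in $\lessapprox1$ classes modulo $q'^d\le N$. So the count is $\lessapprox N^tW_i^{-2d/3}$, which proves (\ref{energy}).

Next we show that
\begin{equation}\label{lower}
P_i\ge W_i^{-2p}\quad\text{on }F_i\qquad(1\le i\le m+1).
\end{equation}
On $F_0$ we have $|P_0|\ge Z\ge W_1^p$. So Lemma \ref{nest} gives $P_1\ge W_1^p-1\ge1$ on $F_1$. For $i\ge2$, induction, Lemma \ref{nest} and (\ref{energy}) give
$$
P_i\ge W_i^{-p}W_{i-1}^{-4p}-W_{i-1}^{-d/2}\ge W_i^{-2p}\quad\text{on }F_i,
$$
because $\rho>4$ and $2p\rho<d/2$. As $F_{m+1}$ is not empty, it follows that
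\begin{equation}\label{big}
\|P_{m+1}\|_\infty\ge U_{m+1}^{-2p}=N^{-8Jd^{-\delta}}.
\end{equation}

On the other hand, let $w$ occur in $P_{m+1}$, with $|w|=t\le T$. Write $\phi(w)=\sum_{i\le t}\sigma_in_i^d$, where $n_i\in\mathcal B$ and no integer occurs with both signs. Let $q$ be the largest divisor of $q_{m+1}$ coprime to $2n_1\cdots n_t$. There are $\lessapprox1$ possibilities for $q$, and $q\gtrapprox U_{m+1}^{1/2}$. Hence $q^d\ge N^J$ and $q\le N^{1/J}$.

The gcd conditions in (\ref{cong}) hold as well. This is clear if $n_i=n_j$. If $n_i>n_j$, write $n_i/n_j=a/b$ in lowest terms; then (\ref{bad}) fails because $a\mid n_i$ and $n_i\in\mathcal B$. Proposition \ref{prop-cong} therefore yields
$$
\|P_{m+1}\|_\infty\lessapprox\sum_{1\le t\le T}N^{-\frac t2+\frac t3+\frac1{10}}\lesssim N^{-\frac1{15}}.
$$
This contradicts (\ref{big}) when $d^\delta>120J$. Thus $\Delta=0$, and Theorem \ref{thm1} follows from Proposition \ref{prop-cong}.

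\section{Arithmetic lemmas}

The first lemma is a form of the determinant method. It is important that its conclusion does not depend on the degree or the height of $G$.

\begin{lemma}\label{det}
Given $r,K\ge1$ and $0<\beta\le1$, there is $K'=K'(r,K,\beta)>K$ such that the following holds for large $N$. Let $q$ be squarefree and let $k\in\mathbb N$ satisfy $q^k\ge N^\beta$. Let $G\in\Q[y_1,\dots,y_r]$ have denominators coprime to $q$. Let $y_0\in\Z^r$, and let $\mathcal Y\subset(y_0+q^{2k}\Z^r)\cap[-N^3,N^3]^r$. Suppose that for every $\ell\mid q$,
\begin{itemize}
\item some coefficient of the polynomial $G(y_0+\ell^ku)$ has valuation at most $Kk$,
\item $v_\ell(G(y))\ge K'k$ for all $y\in\mathcal Y$.
\end{itemize}
Then a non-zero polynomial of degree at most $K'$ vanishes on $\mathcal Y$.
\end{lemma}

\begin{proof}
Put $L=\lceil7r/\beta\rceil D$ and $S=D^r$, where the integer $D$ is so large that $KL^{r-1}\le S/2$. Take $K'=K+L$. Consider the $S$ monomials of degree less than $D$ in each variable. It suffices to show that the matrix $\mathsf M$ of their values at any $S$ points of $\mathcal Y$ is singular.

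Fix $\ell\mid q$, and write $G(y_0+\ell^ku)=\ell^aG^*(u)$, where $G^*\in\Z_{(\ell)}[u]$ is non-zero modulo $\ell$ and $a\le Kk$. The coefficient of $u^\alpha$ on the left is divisible by $\ell^{k|\alpha|}$. So the leading monomial $u^\gamma$ of $G^*$ modulo $\ell$, in a fixed monomial order, has $|\gamma|\le K$. We apply the division algorithm modulo $\ell$ a total of $kL$ times. It shows that every element of $\Z_{(\ell)}[u]$ is congruent, modulo the ideal $(G^*,\ell^{kL})$, to a combination of monomials not divisible by $u^\gamma$.

Now evaluate at $u=(y-y_0)/\ell^k$ with $y\in\mathcal Y$. Then $G^*(u)$ and all monomials in $u$ of degree at least $L$ vanish modulo $\ell^{kL}$. At most $KL^{r-1}\le S/2$ monomials remain. So $\mathsf M$ is congruent modulo $\ell^{kL}$ to a matrix of rank at most $S/2$, and $v_\ell(\det\mathsf M)\ge kLS/2$.

If $\det\mathsf M\ne0$, we conclude that $|\det\mathsf M|\ge N^{\beta LS/2}\ge N^{7rDS/2}$. This contradicts the trivial bound $S!\,N^{3rDS}$.
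\end{proof}

We need a weak form of a theorem of Brownawell and Masser \cite{BM}.

\begin{theorem}[Brownawell--Masser]\label{bm}
Let $u_1,\dots,u_n$ be non-zero rational functions on a smooth complex projective curve of genus $g$, with all zeros and poles in a finite set $S$. If $u_1+\dots+u_n=0$ and no proper non-empty subsum vanishes, then every $u_i/u_j$ has degree at most $n^2(|S|+2g)$.
\end{theorem}

A {\it cone} is a subvariety of $\C^t$ defined by homogeneous polynomials, which we call forms.

\begin{lemma}\label{indep}
Let $Y\subset\C^t$ be an irreducible cone of degree at most $D$, and let $d>t^2(tD+D^2)$. If some coordinate functions are non-zero and pairwise non-proportional on $Y$, then their $d$-th powers are linearly independent on $Y$.
\end{lemma}

\begin{proof}
We may assume that $\dim Y\ge2$. By Bertini's theorem, a generic linear section of the projective variety is an irreducible curve on which these coordinates remain non-zero and non-proportional. Its normalization has $2g\le D^2$, and the coordinates in question have at most $tD$ zeros on it in total. Take a minimal linear relation among the $d$-th powers on this curve, and divide by one of its terms. The ratio of two terms has degree at least $d$, contrary to Theorem \ref{bm}.
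\end{proof}

The last lemma is used only for Theorem \ref{thm2}. It is an analogue for congruences of Jarn\'{\i}k's bound \cite{J} for lattice points on a convex curve. Call a set of integers {\it $q$-separated} if its elements are coprime to $q$ and, for any two elements $m,n$ and any $\ell\mid q$, the congruence $m^{d(d-1)}\equiv n^{d(d-1)}\pmod\ell$ implies $m\equiv n\pmod\ell$. The integers coprime to $q$ can be partitioned into at most $d^{2\omega(q)}$ such sets.

\begin{lemma}\label{jarnik}
Let $q$ be squarefree with all prime factors larger than $d$, and suppose that $Q:=q^d\le N^{4/3}$. Let $\mathcal C\subset[1,N]$ be $q$-separated, and let $c\in\Z$. Then the number of pairs $m\ne n$ in $\mathcal C$ with $n^d-m^d\equiv c\pmod Q$ is $\lessapprox qN^2/Q$.
\end{lemma}

\begin{proof}
For $\ell\mid q$, the numbers $n-m$, $n^{d-1}-m^{d-1}$ and $n^d-m^d$ have the same valuation. Let $Q_0=\gcd(c,Q)$ and $Q'=Q/Q_0$. Every solution has $n=m+Q_0h$, with $0<|h|\le N/Q_0$ and $h$ coprime to $Q'$, and
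$$
\Psi(m,h):=\frac{(m+Q_0h)^d-m^d}{Q_0}\equiv\frac c{Q_0}\pmod{Q'}.
$$
At a solution, both $\Psi_h=dn^{d-1}$ and $\Psi_m=d(n^{d-1}-m^{d-1})/Q_0$ are units modulo $Q'$. By Hensel's lemma, modulo any divisor of $Q'$, each of $m,h$ determines the other up to $\lessapprox1$ choices. Summing over $h$ gives the bound $\lessapprox N/Q_0+N^2/Q$. So we may assume that $Q_0<Q/N$.

Let $Q_1$ be the least positive integer with $Q'\mid Q_1^2$, and let $Q_2=Q'/Q_1$. Then $Q_2\mid Q_1\mid qQ_2$. The solutions $(m,h)$ occupy $\lessapprox Q_1$ classes modulo $Q_1$. Fix one solution in each occupied class. By Taylor's formula, any other solution in that class is $(m,h)+Q_1(v_1,v_2)$, where
\begin{equation}\label{slope}
|v_1|\le\frac N{Q_1},\qquad|v_2|\le\frac{2N}{Q_0Q_1},\qquad v_2\equiv\kappa v_1\pmod{Q_2},
\end{equation}
and $\kappa=-\Psi_m/\Psi_h$ is evaluated at the fixed solution.

Each value of $\kappa$ modulo $Q_2$ comes from $\lessapprox q$ occupied classes. To see this, note that $1+Q_0\kappa=(m/n)^{d-1}$. Let $\ell\mid Q_2$, $a=v_\ell(Q_0)$ and $b=v_\ell(Q_2)$. Then $\kappa$ determines $m/n$ modulo $\ell^{a+b}$ up to $d$ choices. Since $n^d(1-(m/n)^d)\equiv c\pmod{\ell^{a+b}}$ and $v_\ell(c)=a$, this determines $n$ and $m$ modulo $\ell^b$ up to $d$ further choices. So there are $\lessapprox q$ choices for $m$ modulo $Q_1$, and the assertion follows.

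Given $v\ne0$, at most $r=\gcd(v_1,v_2,Q_2)$ values of $\kappa$ satisfy (\ref{slope}). The number of solutions is therefore
$$
\lessapprox Q_1+q\sum_{r\mid Q_2}r\Big(\frac{N^2}{Q_0Q_1^2r^2}+\frac N{Q_1r}\Big)\lessapprox\sqrt{qQ}+\frac{qN^2}Q+q\sqrt N,
$$
where we used $Q/Q_0\le Q_1^2\le qQ$ and $Q/Q_0>N$. The middle term dominates because $Q\le N^{4/3}$.
\end{proof}

\section{Solutions on algebraic cones}\label{alg-sec}

In this section we prove Proposition \ref{prop-cong}. Let $\cS$ be the set of tuples counted there. We may assume that $N$ is large in terms of $t$ and $d$. If $t\le2$ and $J>3$, then $\cS$ is empty, so let $t\ge3$. Note that the hypotheses force $d\ge J^2$.

\begin{lemma}\label{cut}
Given $t$ and $D$, there is a $D'$ such that the following holds if $J$ is large in terms of $t$ and $D$. Let $Y\subset\C^t$ be an irreducible cone of dimension $r>t/3$ and degree at most $D$. Then $\cS\cap Y$ is covered by the zero sets of $O(N^{1/(10t)})$ forms of degree at most $D'$, none of which vanishes identically on $Y$.
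\end{lemma}

Proposition \ref{prop-cong} follows quickly. Start with $Y=\C^t$, and apply the lemma repeatedly to the irreducible components of the intersections. By B\'ezout's theorem, after at most $t$ rounds $\cS$ is covered by $O(N^{1/10})$ cones of dimension at most $t/3$, with degrees bounded in terms of $t$. Each of them contains $O(N^{t/3})$ integer points of $[1,N]^t$.

It remains to prove Lemma \ref{cut}. Below, ``bounded'' means bounded in terms of $t$ and $D$ only, and the same applies to the exponent in $N^{O(1)}$.

\subsection{Integral coordinates}
We may assume that
\begin{equation}\label{dense}
\text{every form of degree at most $tD$ vanishing on $\cS\cap Y$ vanishes on $Y$,}
\end{equation}
since otherwise one form suffices. In particular no coordinate vanishes identically on $Y$. Since $Y$ is cut out by forms of degree $D$, it also follows that $Y$ is defined over $\Q$. We remove from $q$ its prime factors up to $tD$. We still have $q^d\ge N^{J/2}$, and (\ref{cong}) still holds on $\cS$.

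Let ${\rm Ch}(\lambda_1,\dots,\lambda_r)$ be the Chow form of $Y$, normalized to have coprime integer coefficients. It is a polynomial in the coefficients of $r$ linear forms, homogeneous of degree $\deg Y$ in each, and it vanishes exactly when they have a common zero on $Y\setminus\{0\}$. Its total degree is less than every $\ell\mid q$. By the Chinese remainder theorem, we can choose $\lambda_1,\dots,\lambda_r$ with integer coefficients in $[0,q)$ such that $c:={\rm Ch}(\lambda)$ is coprime to $q$. Put $y=\lambda(x)$ and $\mathcal O=\Z[1/c]$. On $\cS$ we have $|y_i|\le N^2$.

Fix $j$. For $x\in Y$, the $r$ linear forms $\xi\mapsto x_j\lambda_i(\xi)-y_i\xi_j$ vanish at $\xi=x$, so ${\rm Ch}$ vanishes at them. This is a homogeneous relation between $y$ and $x_j$, of degree $r\deg Y\le tD$, in which $x_j^{r\deg Y}$ has coefficient $c$. Hence every $x_j$ is integral over $\mathcal O[y]$ on $Y$.

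It follows that $y_1,\dots,y_r$ are algebraically independent on $Y$, and that $\Q(Y)$ has bounded degree over $\Q(y)$. As $\mathcal O[y]$ is integrally closed, the form $\Phi=\sum_j\sigma_jx_j^d$ satisfies
\begin{equation}\label{minpoly}
\Phi^m+G_1(y)\Phi^{m-1}+\dots+G_m(y)=0\quad\text{on }Y,
\end{equation}
where $m$ is bounded and $G_i\in\mathcal O[y]$. Taking homogeneous parts, we may assume that each $G_i$ is a form.

\subsection{Local expansions}
Let $P_j$ be the irreducible form with coprime integer coefficients such that $P_j(y,x_j)=0$ on $Y$. Its degree is at most $tD$. By (\ref{dense}), it is up to scalars the only form of its degree which vanishes at all $(\lambda(x),x_j)$ with $x\in\cS\cap Y$. By Cramer's rule its coefficients are $N^{O(1)}$. Let $P_j'$ be its derivative in the last variable. The form $H(x)=\prod_jP_j'(y,x_j)$ has bounded degree and does not vanish identically on $Y$.

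Let $x\in\cS\cap Y$, with $H=H(x)\ne0$. Let $h=(h_1,\dots,h_r)$ be variables, and consider the equation
$$
P_j(y+H^2h,\,x_j+Hz_j)=0 .
$$
After division by $HP_j'(y,x_j)$, it expresses $z_j$ as an integer polynomial in $(h,z_j)$ with no constant term and no term linear in $z_j$ alone. So it has a unique solution $z_j\in\Z[[h]]$ with $z_j(0)=0$, and the coefficients of $z_j$ of order less than $t$ are $N^{O(1)}$. Put $X_j(h)=x_j+Hz_j(h)$.

Near $(y,x)$, the equations $P_j=0$ define a smooth graph of dimension $r$ in $\C^{r+t}$. This graph contains the local part of $\{(\lambda(x'),x'):x'\in Y\}$, which has the same dimension, so the two agree. Thus $X(h)$ parametrizes $Y$ near $x$, and $\lambda(X(h))=y+H^2h$. We set
$$
\varphi_x(h)=\Phi(X(h))\in\Z[[h]].
$$
By (\ref{cong}), $q^d$ divides $\varphi_x(0)$. Let $g_x$ be the greatest common divisor of $q^d$ and all coefficients of $\varphi_x$ of order less than $t$. We claim that there is a bounded $C_1$ such that
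\begin{equation}\label{gx}
g_x\le N^{C_1}
\end{equation}
for all $x\in\cS\cap Y$ outside the zero set of one form of bounded degree, not identically zero on $Y$.

To prove this, partition $\{1,\dots,t\}$ into classes $I_1,\dots,I_b$ according to proportionality of the coordinates on $Y$, and pick $j_a\in I_a$. Then $Y$ lies in a linear space of dimension $b$, so $b\ge r>t/3$. Hence some class has at most two elements. Moreover
$$
\varphi_x(h)=\sum_{a=1}^b\gamma_a\big(X_{j_a}(h)/x_{j_a}\big)^d,\qquad\gamma_a=\sum_{j\in I_a}\sigma_jx_j^d .
$$
For a class with at most two elements, the definition of $\cS$ gives $\gcd(\gamma_a,q^d)\le N^3$.

By Lemma \ref{indep}, the functions $x_{j_a}^d$ are linearly independent on $Y$. By the classical criterion of generalized Wronskians, there are multi-indices $\alpha_1,\dots,\alpha_b$ of order less than $b$ such that
$$
W=\det\big(x_{j_a}^{-d}\,\partial_y^{\alpha_i}x_{j_a}^d\big)_{i,a}
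$$
is a non-zero rational function on $Y$. By implicit differentiation, $W$ is a form of bounded degree divided by a power of $Hx_1\cdots x_t$; the exponent $d$ enters only through the coefficients. We discard the zeros of $H$ and of this numerator.

At any remaining $x$, let $\mathsf M$ be the matrix of the coefficients of $h^{\alpha_i}$ in
$$
(x_1\cdots x_t)^t\big(1+Hz_{j_a}(h)/x_{j_a}\big)^d.
$$
It is an integer matrix with entries $N^{O(1)}$, since we may assume $d^t\le N$. It is non-singular because $W(x)\ne0$. As $g_x$ divides every entry of $\mathsf M\gamma$, it divides every $\gamma_a\det\mathsf M$. Choosing a class with at most two elements, we get $g_x\le N^3|\det\mathsf M|$. This proves (\ref{gx}).

\subsection{Construction of the auxiliary forms}
Let $\beta=1/(50t^2)$. Since $q\le N^{1/J}$, we can choose $k\in\mathbb N$ with $N^\beta\le q^k\le N^{2\beta}$. Then $d\ge Jk$. Put $C_2=2C_1/\beta+t$. Using Lemma \ref{det}, define the bounded numbers
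$$
K_0=0,\qquad K_i=K'\big(r,\,K_{i-1}+C_2,\,\beta/(2m)\big)\quad(1\le i\le m).
$$
We take $J>K_m$.

Let $x$ satisfy (\ref{gx}). The primes $\ell\mid q$ with $v_\ell(g_x)>2C_1k/\beta$ have product at most $q^{1/2}$. Let $\ell$ be any other prime factor of $q$. For $\psi\in\Z_{(\ell)}[[h]]$, let $\nu(\psi)$ be the least valuation of a coefficient of $\psi(\ell^ku)$. By Gauss's lemma, $\nu(\psi\psi')=\nu(\psi)+\nu(\psi')$. Since $v_\ell(g_x)<d$, some coefficient of $\varphi_x$ of order less than $t$ has valuation $v_\ell(g_x)$. Hence $\nu(\varphi_x)\le C_2k$.

Define $\psi_0=1$ and
\begin{equation}\label{horner}
\psi_i=\varphi_x\psi_{i-1}+G_i(y+H^2h)\qquad(1\le i\le m).
\end{equation}
By (\ref{minpoly}), $\psi_m=0$. So there is a least $i\ge1$ with $\nu(\psi_i)>K_ik$. For this $i$ we have $\nu(\varphi_x\psi_{i-1})\le(K_{i-1}+C_2)k<\nu(\psi_i)$, and therefore
\begin{equation}\label{c1}
\nu\big(G_i(y+h)\big)\le\nu\big(G_i(y+H^2h)\big)\le(K_{i-1}+C_2)k .
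\end{equation}
Setting $h=0$ in (\ref{horner}), we also get
\begin{equation}\label{c2}
v_\ell(G_i(y))\ge\min(K_ik,d)=K_ik .
\end{equation}
By pigeonholing, there are an index $i$ and a divisor $q'\ge q^{1/(2m)}$ of $q$ such that (\ref{c1}) and (\ref{c2}) hold for every $\ell\mid q'$.

Group the points $x$ according to $i$, $q'$ and the class of $y$ modulo $q^{2k}$. There are at most $mqN^{4\beta t}=O(N^{1/(10t)})$ groups. Fix a group, let $y_0$ be one of its values of $y$, and put
$$
\mathcal Y=\big\{s\lambda(x):\ x\text{ in the group},\ 1\le s\le N,\ s\equiv1\ (\mathrm{mod}\ q^{2k})\big\}.
$$
Since $G_i$ is a form, (\ref{c2}) holds on $\mathcal Y$. Lemma \ref{det}, applied to $G_i$ and $q'$, gives a non-zero polynomial of degree at most $K_m$ vanishing on $\mathcal Y$.

There are more than $K_m$ values of $s$. So each homogeneous component of this polynomial vanishes at $\lambda(x)$ for all $x$ in the group. A non-zero component, composed with $\lambda$, is not identically zero on $Y$, because $y_1,\dots,y_r$ are algebraically independent there. This proves Lemma \ref{cut}, and completes the proofs of Proposition \ref{prop-cong} and Theorem \ref{thm1}.

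\section{Proof of Theorem \ref{thm2}}

Let $p=\theta d$. We may assume that $d$ is large in terms of $\theta$, since (\ref{eq1}) is trivial for $\e\ge\frac12$. We assume that $\Delta>0$ and use the notation of Sections \ref{extremal} and \ref{cosets}. Set
$$
U=N^{\frac4{3d}},\qquad\tau=\frac{1-2\theta}6,\qquad c=\frac{\tau\theta}4,\qquad K=\sqrt d,\qquad L=\lceil2K/c\rceil .
$$
Note that $U^{p/2}=N^{2\theta/3}$ and $U^{K+L}=N^{O_\theta(d^{-1/2})}$. We will reach a contradiction from the assumption
\begin{equation}\label{Zbig}
Z\ge N^{1/K}U^L .
\end{equation}
Since $N^\Delta\lessapprox Z^p$ by (\ref{E}), this gives $\Delta/p=O_\theta(d^{-1/2})$, as required.

\subsection{A bilinear estimate}

\begin{lemma}\label{bilinear}
Let $q_0,q_1\in(U/R,U]$ be coprime and squarefree. Let $g$ be a $u$-piece in which $\gcd(n,q_0)$ and $\gcd(n,q_1)$ are constant and at most $U^{\tau/2}$. Let $A,B\subset\T$ be invariant under $\Gamma_{q_1}$ and $\Gamma_{q_0}$, respectively. Then
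$$
\int_{A\cap B}|g|^2\lessapprox\frac Nu|A\cap B|+N^{\frac23+\tau}|A|^{\frac12}|B|^{\frac12}.
$$
\end{lemma}

\begin{proof}
Let $q_i'$ be obtained from $q_i/\gcd(n,q_i)$ by removing the primes up to $d$. Then $q_i'^{\,d}\gtrapprox N^{4/3-2\tau/3}$. After splitting $g$ into $\lessapprox1$ subsums, we may assume that the set of its $n$ is $q_0'q_1'$-separated. By Lemma \ref{jarnik}, each class modulo $q_i^d$ then contains $n^d-m^d$ for $\lessapprox N^{2/3+\tau}$ pairs $m\ne n$.

Expand $|g|^2$. The diagonal gives the first term. For the other terms, we first average over a coset $x+\Gamma_{q_0}+\Gamma_{q_1}$. There $1_A$ is a function on $\Gamma_{q_0}$ and $1_B$ is a function on $\Gamma_{q_1}$. Let $\widehat A_x$ and $\widehat B_x$ be their normalized Fourier transforms, which have periods $q_0^d$ and $q_1^d$. By the Cauchy--Schwarz inequality and Parseval's identity, the average is at most
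$$
\sum_{m\ne n}\big|\widehat A_x(n^d-m^d)\widehat B_x(n^d-m^d)\big|\lessapprox N^{\frac23+\tau}\widehat A_x(0)^{\frac12}\widehat B_x(0)^{\frac12}
$$
in modulus. Now integrate in $x$ and use the Cauchy--Schwarz inequality again.
\end{proof}

\subsection{Density increment}
Apply Lemma \ref{split} to $f$, $E$ and $U$, and call the resulting modulus $q_0$. It stays fixed from now on. Split $f$ according to $\gcd(n,q_0)$. By pigeonholing we find a subsum $g_0$, in which this gcd has a constant value $r_0$, and a set $F_0$ with
$$
|g_0|\gtrapprox Z\sqrt N\ \text{ on }F_0,\qquad|F_0|\gtrapprox|E|/U,\qquad|F_0+\Gamma_{q_0}|\lessapprox N^{2\theta/3}|E| .
$$
By (\ref{cheb}), $|F_0|\lessapprox r_0^{-p/2}|E|$. Hence $r_0\lessapprox U^{2/p}$, and so $r_0\le U^{\tau/2}$.

A {\it state} $(u,g,F,Y)$ consists of a multiple $u$ of $r_0$, a subsum $g$ of $g_0$ which is a $u$-piece, a number $Y>0$, and a set $F$ of positive measure on which $|g|\ge Y\sqrt{N/u}$. Its density and its potential are
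$$
\alpha=\frac{|F|}{|F+\Gamma_{q_0}|},\qquad\Pi=|F|\,Y^p\alpha^K .
$$
By (\ref{cheb}), every state has $\Pi\lessapprox N^\Delta$. The data $r_0,g_0,F_0$ give an initial state with $Y\gtrapprox Z$ and $\Pi\ge N^{\Delta-K}$.

We construct $L$ further states, each time multiplying $\Pi$ by at least $N^c$. The last one has $\Pi\ge N^{\Delta+K}$, which is the desired contradiction. The $j$-th state will satisfy
\begin{equation}\label{inv}
u\le U^{j+1},\qquad Y\gtrapprox ZU^{-j/2},\qquad\alpha\gtrapprox N^{-2\theta/3}U^{-j-1}.
\end{equation}
This holds for $j=0$. Suppose that it holds for some $j<L$. By (\ref{Zbig}), $Y\ge N^{1/K}$.

Lemma \ref{split} gives $q$, $g'$ and $F'$ such that
$$
|g'|\ge Y'\sqrt{N/(uq)}\ \text{ on }F'+\Gamma_q,\qquad\text{with }Y'\gtrapprox YU^{-1/2}.
$$
The number $q$ divides $n/u$ for some squarefree $n$ with $\gcd(n,q_0)=r_0$, and $r_0\mid u$. So $q$ is coprime to $q_0$. Now split $g$ according to $\gcd(n,q)$. We find a subsum $g''$, in which this gcd has a constant value $r$, and a set $F''\subset F'$ with
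$$
|F''|\gtrapprox|F|/U,\qquad|g''|\gtrapprox Y\sqrt{N/u}\ \text{ on }F''.
$$

Suppose first that $r>U^{\tau/2}$. Then we pass to the state $(ur,g'',F'',Y'')$, where $Y''\gtrapprox Y\sqrt r$. Its density is $\gtrapprox\alpha/U$, so (\ref{inv}) persists. The potential is multiplied by $\gtrapprox N^{\tau\theta/3}U^{-K-1}$, which is enough.

Now suppose that $r\le U^{\tau/2}$. The density of $F''+\Gamma_q$ in $x+\Gamma_{q_0}$ is a function of $x$ invariant under both groups. We intersect $F''$ with one of its dyadic level sets, losing a factor $O(\log N)$. Thus we may assume that $A:=F''+\Gamma_q$ has density between $\alpha'$ and $2\alpha'$ in every coset of $\Gamma_{q_0}$ which it meets. Let $B=F+\Gamma_{q_0}$. Then
$$
|F''|\le|A\cap B|\le2\alpha'|B|=2\alpha'|F|/\alpha,
$$
so $\alpha'\gtrapprox\alpha/U$. We pass to the state $(uq,g',A,Y')$. Its density is at least $\alpha'$, and so it satisfies (\ref{inv}) for $j+1$.

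Lemma \ref{bilinear}, applied to $g''$, gives
$$
Y^2\,\frac Nu\,\frac{|F|}U\lessapprox\frac Nu\,\frac{\alpha'|F|}\alpha+N^{\frac23+\tau}\Big(\frac{|A||F|}\alpha\Big)^{\frac12}.
$$
If the first term on the right dominates, then $\alpha'\gtrapprox Y^2\alpha/U$. Since $|A|\gtrapprox|F|/U$, the potential is multiplied by
$$
\gtrapprox Y^{2K}N^{-2\theta/3}U^{-K-1}\ge N .
$$
If the second term dominates, then $|A|\gtrapprox\alpha N^{2/3-2\tau}(uU)^{-2}|F|$. By (\ref{inv}), the potential is multiplied by
$$
\gtrapprox N^{\frac23-\frac{4\theta}3-2\tau}U^{-3L-K-2}=N^{2\tau-O_\theta(d^{-1/2})}.
$$
In both cases the factor exceeds $N^c$ for large $d$. This completes the construction and the proof of Theorem \ref{thm2}.

\end{document}
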